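\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\inte}{int}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\wt}{\widetilde}

\title[Isotopy of nonsingular closed 1-forms]{Isotopy of nonsingular closed 1-forms in dimension at least 4}
\author{Claude}
\date{Autonomous unpublished manuscript}
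\subjclass[2020]{57R52; 57K40, 57R30, 19J10}

\begin{document}

\begin{abstract}
We show that, on any closed manifold of dimension at least 4, a cohomology class which contains a nonsingular closed 1-form contains infinitely many isotopy classes of such forms. So the uniqueness theorem of Laudenbach and Blank fails above dimension 3 on every manifold and in every such class, rational or irrational. We also show that the fiber of every fibration over the circle can be knotted in infinitely many ways. In dimension 4 we use barbell diffeomorphisms and a mod 2 triple product on the configuration space of two points. In higher dimensions we use the second obstruction to pseudoisotopy.
\end{abstract}

\maketitle

\section*{Introduction}

The isotopy problem for closed 1-forms asks whether two cohomologous nonsingular closed 1-forms on a closed manifold $X$ are isotopic. In dimension 3 they always are, by a theorem of Laudenbach and Blank \cite{LB}. In high dimensions pseudoisotopy theory gives counterexamples; see Laudenbach \cite{Lau} for submersions to the circle and Sikorav \cite{Sik} for tori of dimension at least 6. For general high dimensional manifolds the existence of nonsingular forms was settled by Latour \cite{Lat}, and a one-parameter theory aimed at the isotopy problem was begun by Moraga Ferr\'andiz \cite{Mor}. In dimension 4 the knotted nonseparating spheres of Budney and Gabai \cite{BG} give counterexamples on $S^1\times S^3$. Nontrivial diffeomorphisms of some other fibered 4-manifolds were found by Watanabe \cite{W}, Singh \cite{Sin} and Igusa \cite{I2}.

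In this paper we answer the question for all manifolds of dimension at least 4 and all cohomology classes. Here a form is \emph{nonsingular} if it has no zeros, and two forms are \emph{isotopic} if one is the pull-back of the other by a diffeomorphism isotopic to the identity. By Moser's argument \cite{Mos}, the isotopy classes in a cohomology class are the path components of the space of nonsingular closed forms in that class.

\begin{mainthm}\label{thm A}
Let $X$ be a closed connected smooth manifold of dimension $n\ge4$, orientable or not, and let $\omega$ be a nonsingular closed 1-form on $X$. Then there are diffeomorphisms $\varphi_1,\varphi_2,\dots$ of $X$, homotopic to the identity, so that no two of the forms $\varphi_i^\ast\omega$ are isotopic. All of these forms are cohomologous to $\omega$ and homotopic to $\omega$ through nowhere zero 1-forms.
\end{mainthm}

As far as we know, this statement is not in the literature in any dimension, and no examples in irrational classes have appeared in dimensions 4 and 5.

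When the class of $\omega$ is rational, $\omega$ comes from a fibration over the circle. In that case we can tell the forms apart by a single leaf.

\begin{mainthm}\label{thm B}
Let $X$ be as above and let $p:X\to S^1$ be a smooth fibration with connected fiber. Then there are infinitely many fibrations $p\circ\varphi_i$, all homotopic to $p$, no two of which have ambient isotopic fibers. This holds even if we allow isotopies through homeomorphisms.
\end{mainthm}

To pass from fibrations to irrational classes we use Tischler's approximation \cite{T}. Theorem \ref{thm B} is not enough for this, because the approximating fibration depends on the isotopy which we are trying to rule out. We need one sequence of diffeomorphisms which works for all fibrations in an open cone of classes. This is Theorem \ref{thm: main}. All of our diffeomorphisms are supported in one tube $S^1\times D^{n-1}\subset X$.

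For $n\ge5$ we take the tops of pseudoisotopies of this tube with nonzero second obstruction \cite{HW}, \cite{H}. We push their parametrized Whitehead torsion forward to the circle and show that the result would be zero if the fiber were preserved. Pushing forward lets us ignore the first Postnikov invariant of $X$. (The same device, with a map to $S^2$, is used in \cite{I2}.) This part of the proof is short, given the known theory.

For $n=4$ the realization theorem of \cite{HW} is not available, and most of the paper deals with this case. We use the barbell diffeomorphisms of \cite{BG}, with a commutator as the bar. We detect them by a product of three cohomology classes, called propagators, on an infinite cyclic cover of a bundle of configuration spaces. This is a mod 2 relative of the theta graph invariant of Kontsevich \cite{K}, in the twisted forms due to Lescop \cite{Les} for 3-manifolds and Watanabe \cite{W} for bundles of 4-manifolds. We compute it by cutting and pasting in the manner of Kuperberg and Thurston \cite{KT}.

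What connects this invariant to the isotopy problem is that a fibration has two propagators, a forward one and a backward one. If a diffeomorphism preserves a fiber, then the backward propagator and a large translate of the forward propagator have disjoint supports, so the product is zero. For our barbells the product is 1. The only fact about barbells which we need is their action on homology.

In Section 1 we reduce Theorems \ref{thm A} and \ref{thm B} to Theorem \ref{thm: main}. Section 2 proves that theorem for $n\ge5$. Section 3 defines the triple product. Section 4 constructs the propagators and proves the vanishing statement. In Section 5 we construct the barbells, and in Section 6 we compute their triple product and finish the case $n=4$.

\section{Reduction to the fiber}

Throughout, $X$ is a closed connected smooth manifold of dimension $n\ge4$ and $S^1=\RR/\ZZ$. A \emph{fibration} is a submersion $p:X\to S^1$ with connected fiber $F=p^{-1}(0)$.

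\begin{defn}
A diffeomorphism $\varphi$ of $X$ \emph{knots} $F$ if $\varphi$ is not isotopic, through homeomorphisms, to a homeomorphism $\psi$ with $\psi(F)=F$. Equivalently, $\varphi(F)$ is not topologically ambient isotopic to $F$. Note that $\varphi$ knots $F$ if and only if $\varphi^{-1}$ does.
\end{defn}

Fix a nonzero class $u\in H^1(X;\RR)$ and a norm on $H^1(X;\RR)$. Choose an embedded loop $g$ with $u(g)>0$. Replacing it by its square if necessary, we may assume that it has a tubular neighborhood $N=S^1\times D^{n-1}$. Put $\mu=u(g)/(2\|u\|)$ and
\[
U=\{v\in H^1(X;\RR)\,:\,v(g)>\mu\|v\|\}.
\]
This is an open cone containing $u$.

Let $\Diff(N)$ be the group of diffeomorphisms of $N$ which are the identity near $\partial N$. We extend them to $X$ by the identity. Each of them is homotopic to the identity rel $\partial N$, by the straight line homotopy in the universal cover $\RR\times D^{n-1}$. So the derivative gives a homomorphism
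\[
\Der:\pi_0\Diff(N)\to[N/\partial N,SO(n)]=\pi_{n-1}SO(n)\oplus\pi_nSO(n)
\]
to a finitely generated abelian group.

\begin{thm}\label{thm: main}
There are $\varphi_1,\varphi_2,\ldots\in\Diff(N)$ with $\Der(\varphi_i)=0$ so that, for $i\neq j$, $\varphi_i\varphi_j^{-1}$ knots the fiber of every fibration $p$ with $[dp]\in U$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm A} and \ref{thm B}, given Theorem \ref{thm: main}]
For Theorem \ref{thm B} take $u=[dp]$. The fiber of $p\circ\varphi_i$ is $\varphi_i^{-1}(F)$. If it were isotopic to $\varphi_j^{-1}(F)$, then $\varphi_i\varphi_j^{-1}(F)$ would be isotopic to $F$.

For Theorem \ref{thm A} take $u=[\omega]$, which is nonzero since $X$ is closed. On $N$ we have $(\varphi_i^\ast\omega)_x=\omega_{\varphi_i(x)}\circ(D\varphi_i)_x$. Deforming $\varphi_i(x)$ to $x$ and $(D\varphi_i)_x$ to the identity matrix gives a homotopy from $\varphi_i^\ast\omega$ to $\omega$ through nowhere zero forms.

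Suppose that $\varphi_i^\ast\omega$ and $\varphi_j^\ast\omega$ are isotopic. Then $\varphi_i\varphi_j^{-1}$ is isotopic to a diffeomorphism $\psi$ with $\psi^\ast\omega=\omega$. There are arbitrarily $C^0$-small closed forms $\alpha$ so that $[\omega+\alpha]$ is a positive multiple of a primitive integral class in $U$. If $\alpha$ is small enough, the forms
\[
\omega+(1-s)\alpha+s\psi^\ast\alpha,\qquad 0\le s\le1,
\]
are nonsingular. They are cohomologous and they join $\omega+\alpha$ to $\psi^\ast(\omega+\alpha)$. By Moser's argument, $\psi$ is isotopic to a diffeomorphism preserving $\omega+\alpha$. But $\omega+\alpha$ is a multiple of $dp$ for a fibration $p$ with $[dp]\in U$. A diffeomorphism preserving $dp$ carries $F$ to a fiber of $p$, and all fibers of $p$ are isotopic. So $\varphi_i\varphi_j^{-1}$ does not knot $F$, and $i=j$.
\end{proof}

\section{Second obstruction and torsion}

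In this section $n\ge5$. We begin with the two known results which we need.

Let $\cC(N)$ be the group of diffeomorphisms $G$ of $N\times I$ which are the identity near $N\times0\cup\partial N\times I$. The \emph{top} of $G$ is its restriction $\varphi\in\Diff(N)$ to $N\times1$. With $r(x,s)=(x,1-s)$, the usual involution $\varepsilon$ on $\pi_0\cC(N)$ is given by
\begin{equation}\label{eq: involution}
rGr=(\varphi\times id_I)\circ\varepsilon(G).
\end{equation}
Let $\cP^{Diff}$ and $\cP^{Top}$ denote the smooth and topological stable pseudoisotopy spaces. Since $\pi_2N=0$ and $Wh_2(\ZZ)=Wh_3(\ZZ)=0$, the theorems of Hatcher and Wagoner \cite{HW}, as corrected by Igusa \cite{I1}, and of Burghelea and Lashof \cite{BL} give the following. (See also \cite{H}.)

\begin{thm}\label{thm: HW}
The forgetful map and the second obstruction are isomorphisms
\[
\pi_0\cP^{Top}(N)\cong\pi_0\cP^{Diff}(N)\cong Wh_1^+(\ZZ;\ZZ_2)=\ZZ_2[t,t^{-1}]/\ZZ_2.
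\]
A codimension 0 embedding $N\to N$ of degree $d$ acts by $t\mapsto t^d$. For $n\ge5$ the second obstruction $\theta:\pi_0\cC(N)\to\ZZ_2[t,t^{-1}]/\ZZ_2$ is onto, and $\theta(\varepsilon G)$ is obtained from $\theta(G)$ by $t\mapsto t^{-1}$.
\end{thm}

For a compact manifold $M$ let $\cG(M)$ be the group of deformation classes of pairs $(f,K)$, where $f$ is a homeomorphism of $M$ and $K$ is a homotopy from the identity to $f$. There is no condition on the boundary. Let $\cW(M)=\pi_2Wh^{Top}(M)$ be the second homotopy group of Waldhausen's Whitehead space. This is a homotopy functor which is zero on contractible spaces. A pair $(f,K)$ gives a fiber homotopy trivialization of the mapping torus of $f$, and this has a parametrized Whitehead torsion.

\begin{thm}[\cite{St}, based on \cite{DWW}, \cite{WJR}]\label{thm: torsion}
The parametrized Whitehead torsion is a homomorphism $\tau:\cG(M)\to\cW(M)$ with the following properties.
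\begin{enumerate}
\item Conjugating $(f,K)$ by a homeomorphism $r$ replaces $\tau(f,K)$ by $r_\ast\tau(f,K)$.
\item Taking the product with $I$ does not change $\tau$.
\item Suppose that $M=M_1\cup M_2$ is split along a bicollared hypersurface $M_0$ and that $f$ and $K$ preserve each $M_i$. Then $\tau(f,K)=\tau_1+\tau_2-\tau_0$, where $\tau_i$ is the image in $\cW(M)$ of the torsion of the restriction to $M_i$.
\item On pseudoisotopies of $M$, with their homotopies to the identity rel $M\times0$, $\tau$ induces an isomorphism $\pi_0\cP^{Top}(M)\cong\cW(M)$.
\end{enumerate}
\end{thm}

Here (1), (2), (3) are cases of homeomorphism invariance and of the composition, product and sum formulas, and (4) is the stable parametrized $h$-cobordism theorem. By (3), torsion commutes with extension by the identity. So we can identify $\cW(N)=\cW(S^1)$ with $\ZZ_2[t,t^{-1}]/\ZZ_2$ in such a way that $\tau=\theta$ on $\pi_0\cC(N)$, and every map $S^1\to S^1$ of nonzero degree is injective on $\cW(S^1)$.

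We give elements of $\Diff(N)$, and homeomorphisms of $N\times I$ fixing $\partial N\times I$, their straight line homotopies. This makes $\tau$ a homomorphism on both groups.

\begin{lem}\label{lem: top}
If $\varphi$ is the top of $G\in\cC(N)$ and $\theta(G)=t^j$, then $\tau(\varphi)=t^j+t^{-j}$.
\end{lem}

\begin{proof}
Since $r$ is homotopic to the identity, $\tau(rGr)=\tau(G)$ by (1). By \eqref{eq: involution} and (2) this equals $\tau(\varphi)+\tau(\varepsilon G)$.
\end{proof}

\begin{lem}\label{lem: high vanishing}
Let $p$ be a fibration with $[dp]\in U$. If $\varphi\in\Diff(N)$ does not knot $F$, then $\tau(\varphi)=0$.
\end{lem}

\begin{proof}
Write $S^1=A_1\cup A_2$ with $A_1=[-\frac14,\frac14]$ and $A_2=[\frac14,\frac34]$, and put $X_i=p^{-1}(A_i)$. Let $\psi$ be a homeomorphism isotopic to $\varphi$ with $\psi(F)=F$. It acts trivially on $H^1(X;\ZZ)$, so it preserves the two sides of $F$. By uniqueness of collars we may assume that $\psi(X_1)=X_1$ and $p\psi=p$ on $X_1$. Then $\psi(X_2)=X_2$. So there is a homotopy $L$ from $p$ to $p\psi$ which maps $X_i$ into $A_i$ at all times, namely the linear one.

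The straight line homotopy of $\varphi$, followed by the isotopy, is a homotopy $K$ from the identity to $\psi$. By (3), $\tau(\psi,K)$ is the image of $\tau(\varphi)$ in $\cW(X)$. The homotopies $pK$ and $L$ differ by an element of $\pi_1(\mathrm{Map}(X,S^1),p)=\ZZ$, which is generated by rotation of $S^1$. Let $\rho_s$ be a flow on $X$ with $p\rho_s=p+s$. Replace $\psi$ by $\rho_m\psi$ for a suitable integer $m$, and follow $K$ by the isotopy $\rho_s\psi$. This changes neither $p\psi$ nor the class of $(\psi,K)$, and it makes $pK$ homotopic to $L$ rel endpoints. By homotopy lifting we can then deform $K$, rel endpoints, until $pK=L$.

Now $\psi$ and $K$ preserve $X_1$ and $X_2$. By (3), $\tau(\psi,K)$ lies in the sum of the images of $\cW(X_1)$ and $\cW(X_2)$. Both go to zero in $\cW(S^1)$, since each $p|X_i$ is null homotopic. So $(p|N)_\ast\tau(\varphi)=0$. As $p|N$ has nonzero degree, $\tau(\varphi)=0$.
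\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main} for $n\ge5$]
By Theorem \ref{thm: HW} and Lemma \ref{lem: top}, $\tau(\Diff(N))$ is an infinite $\ZZ_2$-vector space. Its quotient by $\tau(\ker\Der)$ is finitely generated, hence finite. So there are $\varphi_1,\varphi_2,\dots$ in $\ker\Der$ with distinct torsions. Now apply Lemma \ref{lem: high vanishing} to $\varphi_i\varphi_j^{-1}$.
\end{proof}

\section{Triple products}

From now on, homology and cohomology have coefficients in $\ZZ_2$ unless we say otherwise.

Let $P$ be a compact ANR with an infinite cyclic cover $\wt P$ and deck transformation $t$. Choose $\lambda:\wt P\to\RR$ with $\lambda t=\lambda+1$ and put
\[
H^\ast_+(P)=\varinjlim_{s\to\infty}H^\ast(\wt P,\{\lambda\le-s\}),\qquad
H^\ast_-(P)=\varinjlim_{s\to\infty}H^\ast(\wt P,\{\lambda\ge s\}).
\]
We let $t$ act on cochains so that it moves their supports by $t$. Then $H^\ast_\pm(P)$ is the cohomology of $P$ with coefficients in a rank one local system over the Novikov field $K_\pm=\ZZ_2((t^{\pm1}))$. In the same way, the compactly supported cohomology $H_c^\ast(\wt P)$ is the cohomology of $P$ with local coefficients in $\Lambda=\ZZ_2[t,t^{-1}]$. It maps to both $H_+^\ast(P)$ and $H_-^\ast(P)$.

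Let $B\subset P$ be a closed ANR over which the cover has a chosen section. Its preimage $\wt B$ is the disjoint union of copies $B_l=t^lB_0$, $l\in\ZZ$. For $a\in H^\ast_\pm(P)$ put
\[
\supp_Ba=\{l\in\ZZ\,:\,a|B_l\neq0\}.
\]

\begin{defn}
Let $a_1,a_2,a_3$ be classes in $H_+^\ast(P)$ or $H_-^\ast(P)$, with both signs occurring. They are \emph{separated} if there is a partition $\ZZ=J_1\sqcup J_2\sqcup J_3$ with $\supp_Ba_i\subset J_i$. In that case lift $a_i$ to a class $\overline a_i$ relative to $\bigcup_{l\notin J_i}B_l$. The product $\overline a_1\overline a_2\overline a_3$ lies in $H_c^\ast(\wt P,\wt B)$. For $z\in H_\ast(P,B)$, the \emph{triple product}
\[
\langle a_1,a_2,a_3;z\rangle\in\ZZ_2
\]
is the value of $\overline a_1\overline a_2\overline a_3$ on the preimage of $z$, which is a locally finite relative cycle.
\end{defn}

\begin{lem}
The triple product does not depend on the lifts or on the partition.
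\end{lem}

\begin{proof}
The product of any two of the lifts is already a class relative to all of $\wt B$. So the result does not depend on the third lift. Also, we can lift $a_i$ relative to the union of all $B_l$ on which it vanishes, and these lifts serve for every partition.
\end{proof}

Being the value of a relative cup product, the triple product has the usual properties. It is symmetric, it is additive in $z$, and it is additive in each $a_i$ as long as the supports stay in $J_i$. It is natural for maps of pairs which respect the covers and the chosen sections. For a closed manifold $T$ and classes $b_i\in H^\ast(T)$ we have
\begin{equation}\label{eq: product formula}
\langle b_1\times a_1,b_2\times a_2,b_3\times a_3;[T]\times z\rangle=(b_1b_2b_3)[T]\cdot\langle a_1,a_2,a_3;z\rangle .
\end{equation}

\section{Propagators}

From now on $n=4$. Let $p$ be a fibration, let $\wt X$ be the corresponding infinite cyclic cover and let $h:\wt X\to\RR$ be a lift of $p$. We give $X\times X$ the cover
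\[
Z=(\wt X\times\wt X)/\ZZ,\qquad t(x,y)=(x,ty),\qquad\lambda(x,y)=h(y)-h(x),
\]
where we divide by the diagonal action. The diagonal of $X\times X$ has the lifts $\Delta_l=\{(x,t^lx)\}$, and $\lambda=l$ on $\Delta_l$.

Let $C$ be the compact 8-manifold obtained from $X\times X$ by replacing the diagonal with its normal sphere bundle. Thus $\partial C$ is the tangent sphere bundle of $X$, and there is a blow-down map $C\to X\times X$. Let $\sigma_l\subset\wt C$ be the 3-sphere over a point of $\Delta_l$.

Let $\varphi$ be a diffeomorphism of $X$ homotopic to the identity. Then $\varphi\times\varphi$ acts on $X\times X$ and on $C$. It has a canonical lift to $Z$, which preserves each $\Delta_l$. Let $M$ and $E$ be its mapping tori on $X\times X$ and on $C$. These are 9-manifolds with infinite cyclic covers $\wt M$ and $\wt E$. We also write $\Delta_l$ for the mapping torus of $\Delta_l$ in $\wt M$. The chosen lifts of $\partial C$ and $\partial E$ are those over $\Delta_0$.

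\begin{lem}\label{lem: propagator}
The groups $H_\pm^\ast(X)$, $H^\ast_\pm(X\times X)$ and $H^\ast_\pm(M)$ are zero. The map $a\mapsto\sum a(\sigma_l)t^l$ gives isomorphisms $H_\pm^3(C)\cong K_\pm$ and $H^3_\pm(E)\cong K_\pm$.
\end{lem}

\begin{proof}
The first two groups vanish because $h:\wt X\to\RR$ and $\lambda:Z\to\RR$ are proper submersions, hence trivial bundles. The third vanishes by the Wang sequence. The second statement now follows from the exact sequence of a pair and the Thom isomorphism for the diagonal, which is connected and has codimension 4.
\end{proof}

\begin{defn}
The \emph{forward} and \emph{backward propagators} $\xi_\pm\in H^3_\pm(E)$ are the classes with value 1 on $\sigma_0$ and value 0 on the other $\sigma_l$. Their restrictions to $C$ do not depend on $\varphi$.
\end{defn}

\begin{prop}\label{prop: vanishing}
Suppose that $\varphi$ does not knot $F$. Then
\[
\supp_{\partial E}\xi_-\subset(-\infty,2],\qquad\supp_{\partial E}\xi_+\subset[-2,\infty).
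\]
Furthermore, $\langle\xi_-,\zeta,t^b\xi_+;[E]\rangle=0$ for every $b\ge5$ and every $\zeta\in H^3_+(E)$ with $\supp_{\partial E}\zeta\subset[3,b-3]$.
\end{prop}

\begin{proof}
Let $\psi$ be a homeomorphism isotopic to $\varphi$ with $\psi(F)=F$. Its lifts to $\wt X$ commute with $t$. So one of them preserves each level $h^{-1}(i)$, $i\in\ZZ$, and hence each block $\wt X_i=h^{-1}[i,i+1]$. Let $O_-\subset Z$ be the interior of the image of $\bigcup_{j-i\le-2}\wt X_i\times\wt X_j$. Define $O_+$ in the same way using $j-i\ge2$. These sets are invariant under $\psi\times\psi$, and
\[
\{\lambda<-2\}\subset O_-\subset\{\lambda\le-1\},\qquad\{\lambda>2\}\subset O_+\subset\{\lambda\ge1\}.
\]
The map $h\times h$ makes $Z$ a fiber bundle over the cylinder $\RR^2/\ZZ(1,1)$, and each of $O_\pm$ is the preimage of a half cylinder bounded by a staircase curve. So the inclusions $O_\pm\subset Z$ are homotopy equivalences.

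The isotopy identifies $\wt M$ with the mapping torus of $\psi\times\psi$ on $Z$, compatibly with $t$ and with the diagonals. Let $\Omega_\pm\subset\wt M$ correspond to the mapping tori of $O_\pm$. The open set $\Omega_-$ contains a neighborhood of the negative end and every $\Delta_l$ with $l\le-3$, and it misses $\Delta_0$. Since $H^\ast(\wt M,\Omega_-)=0$, we have
\[
H^3(\wt M-\Delta_0,\Omega_-)\cong H^4(\wt M,\wt M-\Delta_0)=\ZZ_2 .
\]
Pull the generator back by the blow-down map. This gives a class on $\wt E$ with one boundary component removed, hence on $\wt E$. Its value is 1 on $\sigma_0$ and 0 on the other spheres, which are collapsed to points. By Lemma \ref{lem: propagator} it is a lift of $\xi_+$ relative to the preimage of $\Omega_-$. In the same way $\xi_-$ has a lift relative to the preimage of $\Omega_+$. This proves the statement about supports.

These lifts of $\xi_-$ and $t^b\xi_+$ can be used in the triple product, with the partition
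\begin{equation}\label{eq: partition}
J_1=(-\infty,2],\qquad J_2=[3,b-3],\qquad J_3=[b-2,\infty).
\end{equation}
Their product is zero, because $\Omega_+\cup t^b\Omega_-=\wt M$ for $b\ge5$.
\end{proof}

To use this proposition we need a third class $\zeta$ with bounded support. We get one by clearing a denominator. The linear bound in the next lemma is what allows us to treat all fibrations in the cone $U$ at once.

\begin{lem}\label{lem: denominator}
There is a constant $\kappa$, independent of $p$, and there is a polynomial $R\in\ZZ_2[t]$, depending on $p$, so that $R(0)=1$, $\deg R\le\kappa\|[dp]\|$ and
\[
\supp_{\partial C}(R\xi_+)\subset[-2,\deg R+2].
\]
\end{lem}

\begin{proof}
Fix a finite cell structure on $X\times X$. The coboundary matrix $\delta:C^3(X\times X;\Lambda)\to C^4(X\times X;\Lambda)$ is obtained from a fixed matrix over the group ring of $H_1(X\times X;\ZZ)$ by replacing each group element with a power of $t$. The exponent depends linearly on $[dp]$. So the breadth of every nonzero minor of $\delta$ is at most $\kappa\|[dp]\|$ for a fixed $\kappa$. Take a nonzero minor of the largest possible size (or 1 if $\delta=0$), and multiply it by a power of $t$ to get a polynomial $R$ with $R(0)=1$. Since $\Lambda$ is a principal ideal domain, $R$ kills the torsion submodule of the cokernel of $\delta$. By Lemma \ref{lem: propagator}, $H^4_c(Z)$ is a torsion module. It lies in this cokernel, so $R$ kills it.

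The Thom isomorphism gives an exact sequence
\[
H_c^3(\wt C)\to\Lambda\to H_c^4(Z)
\]
in which the first map is $a\mapsto\sum a(\sigma_l)t^l$. So some $a\in H_c^3(\wt C)$ maps to $R$. By Lemma \ref{lem: propagator} the images of $a$ in $H^3_\pm(C)$ are $R\xi_\pm$. Therefore $R\xi_+$ and $R\xi_-$ have the same support relative to $\partial C$. By Proposition \ref{prop: vanishing} for the identity map, the first support lies in $[-2,\infty)$ and the second lies in $(-\infty,\deg R+2]$.
\end{proof}

\section{Constructing the barbells}

Let $f$ be a homeomorphism of a space $P$ which is the identity on $Q\subset P$. The \emph{variation} $\var:H_i(P,Q)\to H_i(P)$ sends a relative cycle $z$ to $f(z)-z$. Let $O(P,Q,f)$ be the mapping torus of $f$ with $Q\times D^2$ attached along $Q\times S^1$. Collapsing $P$ in this space gives the suspension of $P/Q$, up to homotopy. So there is a natural exact sequence
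\begin{equation}\label{eq: variation}
H_i(P,Q)\xrightarrow{\var}H_i(P)\to H_i(O(P,Q,f))\to H_{i-1}(P,Q)\xrightarrow{\var}H_{i-1}(P).
\end{equation}

Let $W=S^2\times D^2\,\natural\,S^2\times D^2$. This is a regular neighborhood of two spheres $S_1,S_2$, the \emph{cuffs}, and an arc joining them, the \emph{bar}. Let $D_i\subset W$ be a normal disk to $S_i$. Budney and Gabai \cite[Section 5]{BG} construct a diffeomorphism of $W$, the \emph{barbell map}, which is the identity near $\partial W$ and satisfies
\begin{equation}\label{eq: barbell}
\var(D_1)=S_2,\qquad\var(D_2)=S_1 .
\end{equation}
(See also \cite[Section 2]{KNT}.)

Choose a small 4-ball in the interior of $N$, containing a base point, and two disjoint 3-balls inside it. Let $S_1,S_2$ be their boundaries. The group $\pi_1(N-S_1-S_2)$ is free on $g$ and two meridians $m_1,m_2$ lying in the small ball. For $j\ge1$ let
\[
w_j=[\,g^jm_1g^{-j},\ g^{3j}m_2g^{-3j}\,].
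\]
Let $\gamma_j$ be an embedded arc which goes from $S_1$ to the base point inside the small ball, follows $w_j$, and then goes to $S_2$ inside the small ball. Let $\beta_j\in\Diff(N)$ be the barbell map with cuffs $S_1,S_2$ and bar $\gamma_j$.

For the rest of the paper we fix $j<k$ and a fibration $p$ with $d=\int_gdp>0$, and we put
\[
\varphi=\beta_k\beta_j^{-1}.
\]
After an isotopy, $\gamma_j$ and $\gamma_k$ are disjoint and $\varphi$ is supported in the interior of a regular neighborhood $V$ of $S_1\cup S_2\cup\gamma_j\cup\gamma_k$. Thus
\[
V\cong S^1\times D^3\,\natural\,S^2\times D^2\,\natural\,S^2\times D^2 .
\]
Let $S_0\subset V$ be a circle running along $\gamma_k$ and back along $\gamma_j$, and let $D_0$ be a normal 3-disk to $\gamma_k$. Then $S_0,S_1,S_2$ is a basis of the reduced homology of $V$, and $D_0,D_1,D_2$ are dual to it under intersection.

\subsection{The open book}
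Let $T=O(V,\partial V,\varphi)$. This is a closed 5-manifold.

\begin{lem}\label{lem: open book}
The variation of $\varphi$ on $H_2(V,\partial V)$ is zero, and $H_i(V)\cong H_i(T)$ for $i\le2$. Let $s_0\in H^1(T)$ and $s_1,s_2\in H^2(T)$ be the basis dual to $S_0,S_1,S_2$. Then
\[
(s_0s_1s_2)[T]=1,\qquad s_0s_1^2=s_0s_2^2=0.
\]
\end{lem}

\begin{proof}
Work in the universal cover of $V$, which is infinite cyclic. The lifts of $\gamma_j$ and $\gamma_k$ starting on a given lift $\wt S_1$ end on adjacent lifts $\wt S_2$ and $y\wt S_2$, where $y$ generates the deck group. The lifted barbell maps act trivially on $H_2$ of the cover, since it is carried by the boundary. So \eqref{eq: barbell} shows that the lift of $\varphi$ which fixes the boundary has
\[
\var(\wt D_1)=(1+y)\wt S_2 .
\]
The same holds with the indices 1 and 2 exchanged and $y$ inverted. Projecting to $V$ gives $\var(D_1)=\var(D_2)=0$. Since $H_i(V,\partial V)=0$ for $i\le1$, \eqref{eq: variation} gives the stated isomorphisms. It also shows that $D_1\times I$ closes up to a 3-cycle $\widehat D_1$ in $T$. The intersection number of $\widehat D_1$ with $S_i$ is $D_1\cdot S_i$. So $\widehat D_1$ is Poincar\'e dual to $s_1$.

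The cover of $V$ extends over $T$ and its class reduces to $s_0$. By the displayed formula, $\widehat D_1$ lifts to a chain with boundary $(1+y)\wt S_2$. This says that $s_0\cap\widehat D_1=S_2$. Therefore $(s_0s_1s_i)[T]=s_i(S_2)$ for $i=1,2$. In the same way $(s_0s_2s_i)[T]=s_i(S_1)$.
\end{proof}

\subsection{The complement}
Let $V'$ be $V$ with an outer collar $A$ added, and put
\[
Y=X-\inte V,\qquad Y'=X-\inte V'.
\]
The inclusion $Y'\subset Y$ is a homotopy equivalence. Extend $D_0,D_1,D_2$ across the collar to disks $D_i'$ and write $m_i=\partial D_i'$. So $m_1,m_2$ are meridian circles, as before, and $m_0$ is a 2-sphere.

We can choose a parallel copy $c\subset\partial V'$ of $S_0$ which represents $w_kw_j^{-1}$ in the complement of the cuffs. Removing arcs from a 4-manifold does not change $\pi_1$. So $c$ bounds a singular surface $\Sigma$ of genus two in $Y'$, with symplectic basis
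\[
g^rm_1g^{-r},\quad g^{3r}m_2g^{-3r}\qquad(r=j,k).
\]
In particular $V'$ and $\Sigma$ lift to $\wt X$. Fix a lift of $V'$. We use the same letters for subsets of $V'$ and for their copies in this lift, and we lift $\Sigma$ so that $\partial\Sigma=c$. In $\wt Y'$ the basis curves of $\Sigma$ are then homologous to
\begin{equation}\label{eq: basis curves}
t^{dr}m_1,\quad t^{3dr}m_2\qquad(r=j,k).
\end{equation}

\begin{lem}\label{lem: complement}
We have $H^0_\pm(Y')=0$. A class in $H_\pm^1(Y')$ is determined by its values on the cycles $t^lm_1$, $t^lm_2$. A class in $H^2_\pm(Y')$ is determined by its values on the cycles $t^lm_0$.
\end{lem}

\begin{proof}
Since $H_\pm^\ast(X)=0$, the Mayer--Vietoris sequence gives
\[
H^i(V';K_\pm)\oplus H_\pm^i(Y')\cong H^i(\partial V';K_\pm).
\]
Suppose that a class in $H^i_\pm(Y')$ vanishes on all lifts of the kernel of $H_i(\partial V')\to H_i(V')$. Then its restriction to $\partial V'$ comes from $V'$, so the class is zero. This kernel is zero for $i=0$, is spanned by $m_1,m_2$ for $i=1$, and is spanned by $m_0$ for $i=2$.
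\end{proof}

Let $\eta_0\in H_c^2(\wt Y')$ be Poincar\'e dual to $\Sigma$. For $i=1,2$ let $\eta_i\in H^1_c(\wt Y')$ be given by intersection with the lifted 3-ball bounded by $S_i$. Then $\eta_i(m_i)=1$, and $\eta_i$ vanishes on every other cycle $t^lm_{i'}$ of the same dimension. Each $\eta_i$ has support $\{0\}$ relative to $\partial V'$. For $\eta_0$ this is because $\partial\Sigma=c$. For $\eta_1$ and $\eta_2$ it is because $H_1(\partial V')$ is spanned by $m_1,m_2,c$, and $c$ bounds in $\wt Y'$.

\begin{lem}\label{lem: Borromean}
Let $l_0,l_1,l_2$ be distinct integers. Then $\langle t^{l_0}\eta_0,t^{l_1}\eta_1,t^{l_2}\eta_2;[Y']\rangle=1$ if and only if $(l_1-l_0,l_2-l_0)=(dr,3dr)$ with $r=j$ or $r=k$.
\end{lem}

\begin{proof}
We may assume that $l_0=0$. The product of the lifts of $t^{l_1}\eta_1$ and $t^{l_2}\eta_2$ is a class relative to the whole boundary, and the triple product is its value on $\Sigma$. Both lifts pull back to $H^1(\Sigma,\partial\Sigma)$. On a surface with symplectic basis $x_r,y_r$, the product of two such classes $a,a'$ is $\sum_r\bigl(a(x_r)a'(y_r)+a(y_r)a'(x_r)\bigr)$. Now use \eqref{eq: basis curves}.
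\end{proof}

\section{Computing the triple product}

For a connected compact codimension 0 submanifold $X_0\subset X$, let $C(X_0)\subset C$ be the preimage of $X_0\times X_0$. This set is locally semialgebraic, and it is homotopy equivalent to the complement of the diagonal in $\inte X_0\times\inte X_0$. The diagonal has codimension 4. So $C(X_0)\to X_0\times X_0$ induces isomorphisms in homology and cohomology in degrees at most 2, with any local coefficients. On $H_3$ it is onto, and its kernel is generated by a normal sphere of the diagonal.

The map $\varphi\times\varphi$ is the identity on $C(Y)$. We fill in that part of $E$. Put $P=\partial C\cup C(V')$, $Q=P\cap C(Y)$ and
\[
\widehat E=O(C,C(Y),\varphi\times\varphi),\qquad B=O(P,Q,\varphi\times\varphi)\subset\widehat E.
\]
The cover of $E$ extends over $\widehat E$. The chosen section over $\partial E$ extends over $B$, by taking pairs of points in the same lift of $V'$. The pair $(\widehat E,B)$ contains the three pairs
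\[
(E,\partial E),\qquad T\times(Y',\partial V'),\qquad(Y',\partial V')\times T.
\]
Over $T\times Y'$ the cover is $T\times\wt Y'$, and $T\times t^l\partial V'$ lies in $B_l$.

\begin{lem}\label{lem: cycle}
In $H_9(\widehat E,B)$ we have $[E]=[T\times Y']+[Y'\times T]$.
\end{lem}

\begin{proof}
Away from $B$, the 10-dimensional piece $C(Y)\times D^2$ is an open subset of $Y\times Y\times D^2$. There its boundary consists of $Y\times Y\times S^1$, $\partial V\times Y'\times D^2$ and $Y'\times\partial V\times D^2$. Away from $B$, the manifold $E$ consists of $Y\times Y\times S^1$ and the mapping tori of $V\times Y'$ and $Y'\times V$. When we add these chains, $Y\times Y\times S^1$ cancels and $T\times Y'$ and $Y'\times T$ remain.
\end{proof}

\begin{lem}\label{lem: extend}
The propagators $\xi_\pm$ extend to classes $\widehat\xi_\pm\in H^3_\pm(\widehat E)$.
\end{lem}

\begin{proof}
The restriction of $\xi_\pm$ to $C(Y)\times S^1$ is $\xi'\times1+\xi''\times\iota$, where $\iota$ generates $H^1(S^1)$. We have to show that
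\[
\xi''\in H^2_\pm(C(Y))=H_\pm^2(Y\times Y)
\]
is zero. Use the K\"unneth formula over the field $K_\pm$ and apply Lemma \ref{lem: complement} to both factors. (On the first factor $t$ is inverted, so the lemma is used with the opposite sign.) It shows that $\xi''$ is determined by its values on the tori $\partial D_i\times t^lm_{i'}$ with $i,i'\in\{1,2\}$. These are the values of $\xi_\pm$ on the cycles $(\partial D_i\times S^1)\times t^lm_{i'}$. Since $\var(D_i)=0$, the torus $\partial D_i\times S^1$ bounds in the mapping torus of $\varphi|V$. So these cycles bound in $\wt E$.
\end{proof}

\begin{lem}\label{lem: normal form}
For any such extension, the restriction of $\widehat\xi_\pm$ to $T\times Y'$ is
\[
s_0\times\eta_0+s_1\times\eta_1+s_2\times\eta_2+1\times\eta_3^\pm,
\]
where $\eta^\pm_3\in H^3_\pm(Y')$ has support $\{0\}$ relative to $\partial V'$.
\end{lem}

\begin{proof}
Decompose the restriction by the K\"unneth formula. There is no term involving $H^3(T)$, since $H^0_\pm(Y')=0$. The coefficient of $s_i$ takes the value $\xi_\pm(S_i\times t^lm_{i'})$ on a cycle $t^lm_{i'}$ of the appropriate dimension. Now $S_i\times t^lm_{i'}$ bounds the 4-chain $S_i\times t^lD'_{i'}$ in $Z$. If $i\ne i'$ this chain misses the diagonals. If $i=i'$ it meets them transversely in one point, which lies on $\Delta_l$. So the value is 0 in the first case and $\xi_\pm(\sigma_l)$ in the second. By Lemma \ref{lem: complement} the coefficient of $s_i$ is $\eta_i$. In the same way $\mathrm{pt}\times t^l\partial V'$ is homologous to $\sigma_l$, which gives the support of $\eta_3^\pm$.
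\end{proof}

Exchanging the two points of a configuration gives an involution of $(\widehat E,B)$ and of its cover. It inverts $t$, sends $B_l$ to $B_{-l}$, and carries an extension of $\xi_\pm$ to an extension of $\xi_\mp$. So Lemma \ref{lem: normal form} also describes the restrictions to $Y'\times T$, with $t$ replaced by $t^{-1}$. In particular $\widehat\xi_\pm$ vanishes on the copies of $T\times\partial V'$ and $\partial V'\times T$ in $B_l$ for $l\neq0$. The next lemma lets us deduce vanishing on all of $B_l$.

\begin{lem}\label{lem: generators}
$H_3(B)$ is generated by the images of $H_3(\partial C)$, $H_3(T\times\partial V')$ and $H_3(\partial V'\times T)$.
\end{lem}

\begin{proof}
We use the exact sequence $H_3(P)\to H_3(B)\to H_2(P,Q)$ from \eqref{eq: variation}.

The intersection $\partial C\cap C(V')$ is the sphere bundle over $V'$. Its second homology $H_2(V')$ maps to $H_2(C(V'))=H_2(V'\times V')$ by the diagonal, which is injective. So, by Mayer--Vietoris, $H_3(P)$ is generated by $H_3(\partial C)$ and $H_3(C(V'))$. The last group is generated by a normal sphere, which lies in $\partial C$, and the cycles $S_i\times c$ and $c\times S_i$ for $i=1,2$. These lie in $T\times\partial V'$ and $\partial V'\times T$.

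Next, $P=C(V')\cup Q$ and $C(V')\cap Q=C(A)$. By excision and the five lemma,
\[
H_2(P,Q)=H_2(C(V'),C(A))=H_2(V'\times V',A\times A).
\]
Since $H_\ast(A)\to H_\ast(V')$ is onto, this group is the kernel of $H_1(A\times A)\to H_1(V'\times V')$. So it is spanned by $D_i\times y_0$ and $y_0\times D_i$ for $i=1,2$, where $y_0\in\partial V'$. These are the images of the classes $\widehat D_i\times y_0\in H_3(T\times\partial V')$ and $y_0\times\widehat D_i\in H_3(\partial V'\times T)$.
\end{proof}

\begin{thm}\label{thm: computation}
Let $R$ be as in Lemma \ref{lem: denominator} and suppose that $k\ge5$ and $\deg R<dk$. Put $b=3dk$ and $\zeta=t^{dk}R\xi_+$. Then $\xi_-,\zeta,t^b\xi_+$ are separated on $(E,\partial E)$ by the partition \eqref{eq: partition}, and
\[
\langle\xi_-,\zeta,t^b\xi_+;[E]\rangle=1.
\]
Consequently $\beta_k\beta_j^{-1}$ knots $F$.
\end{thm}

\begin{proof}
We claim that the supports relative to $B$ of $\widehat\xi_-$, $t^{dk}R\widehat\xi_+$ and $t^b\widehat\xi_+$ lie in
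\[
(-\infty,2],\qquad[dk-2,\ dk+\deg R+2],\qquad[b-2,\infty)
\]
respectively. By Lemma \ref{lem: generators} it suffices to check this relative to $\partial C$, $T\times\partial V'$ and $\partial V'\times T$. For $\partial C$ it follows from Lemma \ref{lem: denominator} and from Proposition \ref{prop: vanishing} for the identity map. For the other two it follows from Lemma \ref{lem: normal form} and the remark after it. The middle interval lies in $[3,b-3]$, since $dk\ge5$ and $\deg R<dk$. So the three classes are separated on $(\widehat E,B)$, and hence on $(E,\partial E)$.

By naturality and Lemma \ref{lem: cycle}, the triple product is the sum of the contributions of $T\times Y'$ and $Y'\times T$. For distinct integers $l,l',l''$ put $\nu(l,l',l'')=1$ if the set $\{l,l',l''\}$ is a translate of $\{0,dj,3dj\}$ or of $\{0,dk,3dk\}$, and put $\nu(l,l',l'')=0$ otherwise. Write $R=\sum R_it^i$, and expand the contribution of $T\times Y'$ using Lemma \ref{lem: normal form} and \eqref{eq: product formula}. By Lemma \ref{lem: open book}, the only terms which survive are those in which each of $s_0,s_1,s_2$ occurs once. By Lemma \ref{lem: Borromean} their sum is
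\[
\sum_iR_i\,\nu(0,\ dk+i,\ 3dk).
\]
The contribution of $Y'\times T$ is obtained by inverting $t$. It is
\[
\sum_iR_i\,\nu(0,\,-dk-i,\,-3dk)=\sum_iR_i\,\nu(0,\ 2dk-i,\ 3dk).
\]
Here $0\le i<dk$, so all of these sets have diameter $3dk$. Therefore $\nu=1$ only when the middle entry is $dk$. In the first sum this happens for $i=0$. In the second it never happens. So the total is $R_0=1$.

The last statement follows from Proposition \ref{prop: vanishing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main} for $n=4$]
Choose an integer $k_0\ge\max(5,\kappa/\mu)$. For every fibration $p$ with $[dp]\in U$ we have
\[
\deg R\le\kappa\|[dp]\|<k_0d.
\]
So, by Theorem \ref{thm: computation}, $\beta_k\beta_j^{-1}$ knots the fiber of every such fibration whenever $k>j\ge k_0$.

It remains to arrange that the derivatives vanish. The space $W/\partial W$ is homotopy equivalent to a complex with two 2-cells and one 4-cell. Since $\pi_2SO(4)=0$ and $\pi_4SO(4)$ is finite, the group $[W/\partial W,SO(4)]$ is finite. So each $\Der(\beta_j)$ lies in the torsion subgroup of $[N/\partial N,SO(4)]$, which is finite. Choose $k_0\le j_0<j_1<\cdots$ so that all $\Der(\beta_{j_i})$ are equal, and put $\varphi_i=\beta_{j_i}\beta_{j_0}^{-1}$. Then $\Der(\varphi_i)=0$ and $\varphi_i\varphi_{i'}^{-1}=\beta_{j_i}\beta_{j_{i'}}^{-1}$, as required.
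\end{proof}

This completes the proofs of Theorems \ref{thm A} and \ref{thm B}.

\end{document}
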